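\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\supp}{\operatorname{supp}}
\newtheorem{thm}{Theorem}
\theoremstyle{definition}
\newtheorem*{rems}{Remarks}
\newtheorem*{claim}{Claim}
\newtheorem{exa}{Example}

\begin{document}

\title{Singular Radon Transforms with Lipschitz Coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove $L^p$ bounds, $1<p<\infty$, for maximal functions and singular integrals along variable surfaces, of any dimension and codimension, which are curved to second order and whose tangent vectors are merely Lipschitz. In particular, the conjectures of Zygmund and Stein hold for curved Lipschitz fields of planes.
\end{abstract}
\maketitle

\section{Introduction}

Curvature has long been the main tool for estimating operators which integrate over a lower dimensional set depending on the point of evaluation. Accounts of the subject may be found in \cite{SW} and \cite[Chapter XI]{St}. The basic objects are the maximal function
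\begin{equation}\label{M}
Mf(x)=\sup_{0<r\le r_*}r^{-k}\int_{|t|<r}|f(\gamma(x,t))|\,dt
\end{equation}
and the maximal singular Radon transform
\begin{equation}\label{T}
T_*f(x)=\sup_{0<r<r_*}\Big|\int_{r<|t|<r_*}f(\gamma(x,t))K(x,t)\,dt\Big|.
\end{equation}
Here $x$ lies in an open set $O\subset\R^n$, $t$ lies in the unit ball $B$ of $\R^k$, $1\le k<n$, and $\gamma(x,0)=x$. We take $K$ to be homogeneous of degree $-k$ in $t$, Lipschitz on $O\times S^{k-1}$, and of mean zero on $S^{k-1}$ for each $x$. For smooth $\gamma$, curvature conditions implying boundedness were found by Nagel, Stein and Wainger \cite{NSW} for plane curves, by Phong and Stein \cite{PS} for hypersurfaces, and by Christ, Nagel, Stein and Wainger \cite{CNSW} in general.

The conjectures of Zygmund and Stein, which concern the lines $\gamma(x,t)=x+tv(x)$, suggest that the right regularity in $x$ is Lipschitz; see \cite{DP} for a survey. We take up the problem of whether curvature is still effective at that regularity. Suppose that $\gamma$ is $C^1$ in $t$, and that
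\begin{equation}\label{lip}
Y_i=\partial_{t_i}\gamma\ \text{ is Lipschitz on }O\times B,\qquad 1\le i\le k.
\end{equation}
Then curvature of second order has a meaning, since
\[
Z_{ij}=\partial_{t_j}Y_i-(Y_j\cdot\nabla_x)Y_i,\qquad 1\le i,j\le k,
\]
are bounded measurable functions. We say that $\gamma$ is \emph{curved at} $x_0$ if the vectors $Y_i(x_0,0)$ are independent and there is a compact convex set $\mathcal K\subset(\R^n)^{k\times k}$ such that
\begin{equation}\label{curv}
\begin{split}
\text{(i)}\quad&(Z_{ij}(x,t))\in\mathcal K\text{ for almost every }(x,t)\text{ near }(x_0,0),\\
\text{(ii)}\quad&\text{for each }z\in\mathcal K\text{, the }Y_i(x_0,0)\text{ and the }z_{ij}\text{ span }\R^n.
\end{split}
\end{equation}
If the $Y_i$ are $C^1$, this says just that the $Y_i$ and $Z_{ij}$ span $\R^n$ at $(x_0,0)$. For smooth $\gamma$ it is the condition of \cite{CNSW}, with vector fields and commutators of degree at most two. For smooth hypersurfaces it follows from the nonvanishing of the rotational curvature of \cite{PS}.

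Most earlier results at or near Lipschitz regularity are planar. Bourgain \cite{B} treated the maximal function of a vector field under a sublevel set condition. The parabolas $(t,c(x)t^2)$, with $c$ Lipschitz, were treated in \cite{GHLR} and \cite{DGTZ}, and more general curves in \cite{LY}. The planar conjectures of Stein and Zygmund were recently proved in \cite{O} and by Long \cite{L}, respectively. Long also treats Lipschitz fields of hyperplanes, for $p\ge2$ and odd kernels. In higher codimension, the closest work known to us is that of Li and Zhang \cite{LZ}. They bound $M$, for $p\ge2$, along Lipschitz fields of $k$-planes with $n\le2k$, under geometric hypotheses which control the intersections of two such planes. When $n>2k$, two $k$-dimensional surfaces typically do not meet.

Our main result holds for curved surfaces as well as planes, and has no restriction on the codimension other than \eqref{curv}.

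\begin{thm}\label{t1}
Suppose that $\gamma$ satisfies \eqref{lip} and is curved at each point of a compact set $F\subset O$. If $r_*$ is small enough, then $M$ and $T_*$ are bounded from $L^p(\R^n)$ to $L^p(F)$ for $1<p<\infty$.
\end{thm}

The proof applies also to some families with curvature of higher order.

\begin{thm}\label{t2}
The same conclusion holds for
\[
\gamma(x,t)=x+(t,c_2(x)t^2,\dots,c_n(x)t^n),\qquad t\in\R,
\]
if $c_2,\dots,c_n$ are Lipschitz functions with no zeros in $F$.
\end{thm}

\begin{rems}\hspace*{.2in}
\begin{itemize}
\item[(1)] By the usual density argument, if $f\in L^p$ and $1<p<\infty$, then almost everywhere on $F$ the means of $f$ along $\gamma$ converge to $f$, and the principal value integral exists.

\item[(2)] Let $\gamma(x,t)=x+\sum t_iX_i(x)$, with $X_1,\dots,X_k$ independent Lipschitz vector fields. Then $Z_{ij}=-(X_j\cdot\nabla)X_i$. Theorem~\ref{t1} gives the conclusions conjectured by Zygmund and Stein, for all $p>1$, whenever this field of planes is curved. This allows any codimension up to $k^2$. It covers all $C^1$ distributions which are bracket generating of step two, and their small Lipschitz perturbations.

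\item[(3)] Convexity cannot be dropped from \eqref{curv}. Also, Theorem~\ref{t1} applies to the parabolas $(t,v(x)t+t^2)$ when $v$ is small in the Lipschitz norm, and no H\"older norm of lower order will serve instead. In both cases $M$ may be unbounded for every $p<\infty$.

\item[(4)] We prove nothing about families without curvature. In particular, the conjectures for arbitrary Lipschitz vector fields in $\R^n$, $n\ge3$, are not settled here. Nor do our theorems contain the results quoted above, several of which allow the curvature to vanish.
\end{itemize}
\end{rems}

The smoothing estimate of \cite{CNSW} is obtained by composing the maps $\gamma(\cdot,t)$ and using the regularity of the resulting Jacobians. Under \eqref{lip} these Jacobians are only measurable. We shall instead write the adjoint of a single scale operator as an average of solutions of transport equations. The Jacobians are then absorbed in the unknowns, and the coefficients are Lipschitz.

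In Section 2 we extract two scale invariant conditions from the hypotheses. Section 3 reduces Theorem~\ref{t1} to a smoothing estimate, which is proved in Section 4. Section 5 contains the proof of Theorem~\ref{t2} and the examples for Remark (3).

\section{Proof of Theorem~\ref{t1}}

By compactness it suffices to work near one point of $F$. After an affine change of variables, this point is $0$ and $Y_i(0,0)=e_i$. Put $d=n-k$ and write $x=(x',x'')\in\R^k\times\R^d$. We split $\gamma$, $Z_{ij}$ and the matrix $Y=\partial_t\gamma$ in the same way.

We first write the surfaces as graphs. By \eqref{lip}, the Lipschitz constant of $\gamma(x,t)-x$ in $x$ is $O(|t|)$. Also $Y'$ is close to the identity near the origin. Hence the equation $s=\gamma'(x,t)-x'$ has a local solution $t=\tau(x,s)$, and
\begin{equation}\label{tau}
|s|/2\le|\tau|\le2|s|,\qquad|\nabla_x\tau|\le C|s|,\qquad\partial_s\tau\text{ is Lipschitz}.
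\end{equation}
The function $\gamma''(x,\tau(x,s))-x''$ is Lipschitz, and so is its $s$-derivative, which is $Y''(Y')^{-1}$ evaluated at $(x,\tau)$. Multiply this function by a smooth cutoff in $(x,s)$, equal to $1$ near the origin. We obtain a globally defined family
\begin{equation}\label{graph}
\Gamma(x,s)=(x'+s,\Phi(x,x'+s)),\qquad\Phi(x,x')=x'',
\end{equation}
which agrees with $\gamma(x,\tau(x,s))$ near the origin. Its slope
\[
U(x,u)=\partial_u\Phi(x,u)
\]
is a bounded Lipschitz function on $\R^n\times\R^k$, with values in the $d\times k$ matrices.

We next rescale. Let $\delta_r=\operatorname{diag}(r^{a_1},\dots,r^{a_d})$. For Theorem~\ref{t1} every $a_l$ equals $2$, but with a view to Theorem~\ref{t2} we allow any $a_l\ge1$ in the definitions. For $q\in\R^n$ and $0<r\le1$, set
\[
\Lambda x=\Lambda_{q,r}x=\big(q'+rx',\ \Phi(q,q'+rx')+\delta_rx''\big).
\]
This map has constant Jacobian, and
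\begin{equation}\label{Lam}
|\Lambda x-\Lambda z|\le Cr|x'-z'|+|\delta_r(x''-z'')|.
\end{equation}
In these coordinates the family is again of the form \eqref{graph}, with
\begin{align*}
\Phi^{q,r}(x,u)&=\delta_r^{-1}[\Phi(\Lambda x,q'+ru)-\Phi(q,q'+ru)],\\
U^{q,r}(x,u)&=r\delta_r^{-1}[U(\Lambda x,q'+ru)-U(q,q'+ru)].
\end{align*}
Our first condition is that, for some $L\ge1$ and all $q$ and $r$,
\begin{equation}\label{R}
|U^{q,r}(x,u)-U^{q,r}(z,v)|\le L\big(|x'-z'|+|u-v|+r|x''-z''|\big)
\end{equation}
whenever $|x|,|z|,|u|,|v|\le1$. When $\delta_r=r^2I$, this is immediate from \eqref{Lam}, since $U$ is Lipschitz.

We note two consequences of \eqref{R}. Since $U^{q,r}(0,u)=0$, we have $|U^{q,r}|\le2L$ in the same range. Moreover,
\[
\Phi^{q,r}((0,x''),u)-x''=\int_0^1U^{q,r}((0,x''),\theta u)\,u\,d\theta
\]
has Lipschitz constant at most $Lr$ on $|x''|\le1$. As $q$ is arbitrary, it follows that for all $x'$ and all $|s|\le r$,
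\begin{equation}\label{inv}
x''\mapsto\delta_r^{-1}\Phi((x',\delta_rx''),x'+s)-x''\ \text{ is $Lr$-Lipschitz on }\R^d.
\end{equation}
Thus, if $|s|\le r\le1/(2L)$, the map $\Gamma(\cdot,s)$ has an inverse $X(\cdot,s)$, whose Jacobian is $1+O(r)$. We define
\[
W(y,s)=U(X(y,s),y').
\]
This is the slope at $y$ of the surface which arrives there with parameter $s$.

The second condition says that these slopes do not concentrate. We require a neighborhood $O_1$ of the origin, and $\bar r>0$, $0<\beta\le1$, such that
\begin{equation}\label{N}
\big|\{|s|\le r:\ |\xi+rW(y,s)^T\delta_r^{-1}\eta|\le\theta\}\big|\le C(\theta+r)^\beta r^k
\end{equation}
for all $y\in O_1$, $r\le\bar r$, $\theta>0$, $\xi\in\R^k$ and unit vectors $\eta\in\R^d$.

Let us deduce \eqref{N} from \eqref{curv}. We write $o(1)$ for a quantity whose essential supremum is as small as we please on a small enough neighborhood of the origin. The map
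\[
(x,t)\mapsto(y,s)=(\gamma(x,t),\gamma'(x,t)-x')
\]
differs from $(x,t)\mapsto(x+(t,0),t)$ by a map with Lipschitz constant $o(1)$. It is therefore bi-Lipschitz, and its inverse satisfies
\[
\partial_{s_j}x=-e_j+o(1),\qquad\partial_{s_j}t=e_j+o(1).
\]
Now $W(y,s)=(Y''(Y')^{-1})(x,t)$, where $Y''=o(1)$ and $Y'=I+o(1)$. The chain rule applies almost everywhere, because bi-Lipschitz maps preserve null sets. For the columns $W_i$ of $W$ it gives
\begin{equation}\label{dW}
\partial_{s_j}W_i=\partial_{t_j}Y_i''-\partial_{x_j}Y_i''+o(1)=Z_{ij}''+o(1).
\end{equation}

By (ii) and compactness, the convex set of matrices $\{(\eta\cdot z_{ij}''):z\in\mathcal K\}$ has distance at least $c>0$ from the origin, uniformly in $|\eta|=1$. So there is a matrix $A=A(\eta)$ of Hilbert--Schmidt norm $1$ with $\sum A_{ij}\,\eta\cdot z''_{ij}\ge c$ on $\mathcal K$. Put $G(s)=r\xi+W(y,s)^T\eta$. By (i) and \eqref{dW},
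\[
\sum_{i,j}A_{ij}\,\partial_{s_j}G_i\ge c/2
\]
for almost every $(y,s)$ near the origin. Integrate over a closed cube $P\subset[-\bar r,\bar r]^k$ of side $h$. The divergence theorem yields
\[
\max_P|G|\ge c_1h
\]
for almost every $y$ near $0$, and then for every such $y$ by continuity.

Since $G$ is uniformly Lipschitz, there is a fixed integer $H\ge2$ with the following property. If $P$ is cut into $H^k$ equal cubes, then $|G|>c_1h/2$ on one of them. Starting from $[-r,r]^k$, we discard that cube, subdivide the others, and continue as long as $c_1h/2\ge\theta r$. This shows that
\[
|\{s\in[-r,r]^k:|G(s)|\le\theta r\}|\le C\theta^\beta r^k,\qquad H^{-\beta}=1-H^{-k},
\]
which implies \eqref{N}, as $\delta_r=r^2I$.

From now on we use only \eqref{graph}, with $\Phi$ continuous and $U$ bounded and continuous, together with \eqref{tau}, \eqref{R} and \eqref{N}. The exponents $a_l\ge1$ are arbitrary.

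\section{Proof of Theorem~\ref{t1} (continued): summing the scales}

We begin with the geometry. Write $\|w\|=\max_l|w_l|^{1/a_l}$ for $w\in\R^d$, and
\[
\rho_0(x,y)=\max\big(|y'-x'|,\ \|y''-\Phi(x,y')\|\big).
\]
Suppose that $\rho_0(q,x)\le h$, with $h$ small. The bound $|U^{q,r}|\le2L$, with $r$ a suitable multiple of $h$, gives
\[
\|\Phi(x,u)-\Phi(q,u)\|\le Ch\qquad\text{for }|u-q'|\le2h.
\]
Taking $u=q'$, we get $\rho_0(x,q)\le Ch$. If also $\rho_0(x,y)\le h$, then taking $u=y'$ we get $\rho_0(q,y)\le Ch$. Consequently
\[
\rho(x,y)=\min(1,\rho_0(x,y))+\min(1,\rho_0(y,x))+|x-y|
\]
is a continuous quasi-metric. Since $U$ is bounded, $\rho$ is comparable to $\rho_0$ when either is small. A $\rho$-ball of radius $h$ has measure comparable to $h^{k+\sum a_l}$ if $h\le1$, and to $h^n$ if $h\ge1$. We thus have a space of homogeneous type.

By Christ's theorem \cite[Theorem 11]{C2}, there are $0<\kappa<1$, $\alpha>0$, and partitions $\mathcal D_j$ of $\R^n$ up to null sets, $j\ge0$, each refining the preceding one, with the following properties. Put $\ell_j=\kappa^j$. Every $Q\in\mathcal D_j$ contains a $\rho$-ball of radius $\ell_j/C$, has $\rho$-diameter at most $C\ell_j$, and satisfies
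\begin{equation}\label{bdry}
|\{x\in Q:\rho(x,\R^n\setminus Q)\le\theta\ell_j\}|\le C\theta^\alpha|Q|,\qquad\theta>0.
\end{equation}
Let $E_j$ be the conditional expectation with respect to $\mathcal D_j$. Set $D_0=E_0$, and $D_j=E_j-E_{j-1}$ for $j\ge1$.

Fix $\psi\in C_0^\infty(O_1)$, nonnegative and equal to $1$ near the origin, and a large integer $j_0$. For $j\ge j_0$ we consider operators
\[
R_jf(x)=\int f(\Gamma(x,s))K_j(x,s)\,ds,
\]
where $K_j$ is Lipschitz, is supported in $\supp\psi\times\{|s|\le\ell_j\}$, and satisfies
\begin{equation}\label{ker}
|K_j|+|\nabla_xK_j|+\ell_j|\nabla_sK_j|\le C\ell_j^{-k}.
\end{equation}
We call the $R_j$ \emph{cancellative} if $\int K_j(x,s)\,ds=0$ for all $x$ and $j$. We shall show, for $1<p<\infty$, that
\begin{equation}\label{goal1}
\big\|\sup_j|R_jf|\big\|_p\le C_p\|f\|_p,
\end{equation}
and that in the cancellative case
\begin{equation}\label{goal2}
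\Big\|\sup_J\Big|\sum_{j_0\le j\le J}R_jf\Big|\Big\|_p\le C_p\|f\|_p.
\end{equation}

These bounds imply the theorem. Indeed, let $\phi\ge0$ be smooth and radial, with $\phi=1$ for $|t|\le1/4$ and $\phi=0$ for $|t|\ge1/2$. Consider the kernels
\[
\psi(x)\ell_j^{-k}\phi(t/\ell_j)\qquad\text{and}\qquad\psi(x)K(x,t)\big(\phi(t/\ell_j)-\phi(t/\ell_{j+1})\big).
\]
By \eqref{tau}, the substitution $t=\tau(x,s)$ turns both into kernels satisfying \eqref{ker}, and it preserves their integrals. If $r_*\le\ell_{j_0}/4$, then \eqref{goal1} for the first family bounds $\psi Mf$. The second family is cancellative. Each integral in \eqref{T}, multiplied by $\psi$, differs by $O(\psi Mf)$ from a sum of consecutive terms $R_jf$ of that family.

Let $R_j^*$ denote the transpose. By \eqref{inv},
\begin{equation}\label{adj}
R_j^*g(y)=\int g(X(y,s))\,K_j(X(y,s),s)\,(1+O(\ell_j))\,ds.
\end{equation}
Hence $R_j$ and $R_j^*$ are uniformly bounded on $L^p$, $1\le p\le\infty$. Both enlarge supports by a $\rho$-distance at most $C\ell_j$.

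As is customary for rough operators, a smoothing estimate at a single scale will take the place of regularity of the kernel. This scheme comes from \cite{C1} and \cite{DR}; see also \cite{CNSW}, and \cite{CHW}, where it is used with a H\"older amplitude on a fixed parabola. The estimate is that, for some $\epsilon>0$ and all $m\ge0$,
\begin{equation}\label{smooth}
\|R_j(I-E_{j+m})\|_{2\to2}+\|(I-E_{j+m})R_j\|_{2\to2}\le C(\ell_m^\epsilon+\ell_j^\epsilon).
\end{equation}
We prove it in the next section. In the cancellative case we also need
\begin{equation}\label{canc}
\|R_jE_{j-m}\|_{2\to2}+\|E_{j-m}R_j\|_{2\to2}\le C\ell_m^\epsilon,\qquad0\le m\le j.
\end{equation}

To prove \eqref{canc}, let $Q\in\mathcal D_{j-m}$. Since $R_j1=0$, the function $R_jE_{j-m}f$ vanishes on $Q$ except within distance $C\ell_j$ of the complement of $Q$. By \eqref{bdry}, this layer has measure at most $C\ell_m^\alpha|Q|$. On the layer, the function is bounded by $C$ times the largest mean of $|f|$ over $Q$ and its boundedly many neighbors in $\mathcal D_{j-m}$. Squaring and summing in $Q$ gives the first bound. Next, $|X(y,s)-y|\le C|s|$, so \eqref{ker} and \eqref{adj} give $|R_j^*1|\le C\ell_j\le C\ell_m$. The same argument therefore applies to $R_j^*E_{j-m}$, and \eqref{canc} follows.

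We turn to \eqref{goal2}, assuming as we may that only finitely many $K_j$ are nonzero. By \eqref{smooth}, the operator $R_j-E_{2j}R_jE_{2j}$ has norm $O(\ell_j^\epsilon)$ on $L^2$. It is uniformly bounded on $L^1$ and $L^\infty$, so its $L^p$ norms are summable in $j$. It remains to treat
\[
E_{2j}R_jE_{2j}=\sum_{|l|,|m|\le j}D_{j+l}R_jD_{j+m}.
\]
For integers $l$ and $m$, put $N=\max(|l|,|m|)$ and
\[
T^{l,m}=\sum_{j\ge\max(j_0,N)}D_{j+l}R_jD_{j+m}.
\]
The $D_j$ are mutually orthogonal projections. Hence \eqref{smooth} and \eqref{canc} give
\begin{equation}\label{L2}
\|T^{l,m}\|_{2\to2}\le C\ell_N^\epsilon.
\end{equation}

Moreover, $T^{l,m}$ is of weak type $(1,1)$ with constant $C(1+N)$. To see this, take the maximal cubes $Q$ on which the mean of $|f|$ exceeds $\lambda$. Let $f_Q$ be the mean of $f$ on $Q$. Put $b_Q=(f-f_Q)\chi_Q$ if $Q$ belongs to a generation $i\ge1$, and $b_Q=f\chi_Q$ if $i=0$. Then $f-\sum b_Q$ is bounded by $C\lambda$, and is handled by \eqref{L2}. Let $Q^*$ be the $C\ell_i$-neighborhood of $Q\in\mathcal D_i$, so that $\sum|Q^*|\le C\|f\|_1/\lambda$. Consider the functions
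\[
D_{j+l}R_jD_{j+m}b_Q,\qquad j\ge\max(j_0,N).
\]
They vanish for $j<i-N$, and are supported in $Q^*$ for $j\ge i+N$. There are at most $2N$ others, each of $L^1$ norm at most $C\|b_Q\|_1$. This proves the weak type bound, and the same proof applies to the transpose.

Interpolation and duality now give
\[
\|T^{l,m}\|_{p\to p}\le C_p(1+N)\ell_N^{\epsilon(p)},\qquad\epsilon(p)>0.
\]
A nonempty partial sum of $T^{l,m}f$, over $j\le J$, equals $E_{J+l}T^{l,m}f$. So \eqref{goal2} follows from Doob's inequality, upon summing in $l$ and $m$.

For \eqref{goal1} we write
\[
\sup_j|R_jf|\le\sup_j|R_jE_jf|+\sum_{m\ge1}\sup_{j\ge m}|R_jD_{j+m}f|+\sum_j|R_j(I-E_{2j})f|.
\]
The first term is dominated by the Hardy--Littlewood maximal function associated to $\rho$. The last is bounded on $L^p$, by \eqref{smooth} and interpolation. In the $m$th middle term, we dominate the supremum by an $\ell^2$ sum, and obtain from \eqref{smooth} the $L^2$ bound $C\ell_m^\epsilon$. This term is also uniformly bounded on $L^\infty$, and is of weak type $(1,1)$ with constant $C(1+m)$, by the argument just given. We interpolate and sum in $m$. Only \eqref{smooth} remains to be proved.

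\section{Proof of Theorem~\ref{t1} (continued): estimate \eqref{smooth}}

Let $Q\in\mathcal D_j$ meet $\supp\psi$. Let $Q^\sharp$ be the union of the cubes of $\mathcal D_j$ within distance $C\ell_j$ of $Q$, so that the restriction of $R_jf$ to $Q$ depends only on $f\chi_{Q^\sharp}$. The sets $Q^\sharp$ have bounded overlap. It is therefore enough to prove \eqref{smooth} for $\chi_QR_j$, uniformly in $Q$.

Put $c_0=1/(20L)$. Choose $q\in Q$ and $r=C_0\ell_j$, where the constant $C_0\ge1/c_0$ is so large that
\[
\Lambda_{q,r}^{-1}(Q^\sharp)\subset B_0=\{y\in\R^n:|y|\le c_0\}.
\]
If $j_0$ is large, then $r\le\min(\bar r,1/(2L))$ and $\Lambda(B_0)\subset O_1$. We work in the coordinates given by $\Lambda$, keeping the names $Q$, $Q^\sharp$ and $E_i$. Since $\Lambda$ has constant Jacobian, operator norms are unchanged. The operator $\chi_QR_j$ becomes
\[
Rf(x)=\chi_Q(x)\int f(u,\Phi^{q,r}(x,u))\,b(x,u)\,du,
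\]
where $b(x,u)=r^kK_j(\Lambda x,r(u-x'))$. By \eqref{Lam} and \eqref{ker}, $b$ is uniformly bounded and uniformly Lipschitz. It vanishes for $|u-x'|\ge c_0$.

Let $P_\lambda$ be the Fourier multiplier on $\R^n$ with symbol $\varphi(\zeta/\lambda)$, where $\varphi\in C_0^\infty$ is real, radial, and equal to $1$ near the origin.

\begin{claim}
For $\lambda\ge1$,
\begin{equation}\label{claim}
\|(I-P_\lambda)R^*g\|_2\le C(\lambda^{-\beta/8}+r^{\beta/2})\|g\|_2.
\end{equation}
\end{claim}

Let us first see that the claim implies \eqref{smooth}. Since $a_l\ge1$ and $|U^{q,r}|\le2L$, the cubes of $\mathcal D_{j+m}$ contained in $Q^\sharp$ have Euclidean diameter at most $C\ell_m$ in the present coordinates. Also
\begin{equation}\label{bern}
\|P_\lambda f\|_\infty+\|\nabla P_\lambda f\|_\infty\le C\lambda^{1+n/2}\|f\|_2.
\end{equation}
We split $R^*g=\chi_{Q^\sharp}P_\lambda R^*g+\chi_{Q^\sharp}(I-P_\lambda)R^*g$, and find that
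\begin{equation}\label{fin}
\|(I-E_{j+m})R^*\|_{2\to2}\le C\big(\ell_m\lambda^{1+n/2}+\lambda^{-\beta/8}+r^{\beta/2}\big).
\end{equation}
Next, integration of \eqref{R} shows that $\Phi^{q,r}(x,u)$ is uniformly Lipschitz in $x\in B_0$, for $|u|\le1$. By \eqref{bern}, $RP_\lambda f$ is then Lipschitz on $Q$ with constant $C\lambda^{1+n/2}\|f\|_2$. The operator $R(I-P_\lambda)$ is estimated by the dual of \eqref{claim}. Hence \eqref{fin} holds with $R$ in place of $R^*$. The choice $\lambda=\ell_m^{-1/(n+2)}$ gives \eqref{smooth}.

We now prove the claim, and may suppose that $g$ is supported in $Q$. For $\sigma\in\R^k$ with $|\sigma|\le c_0$, and $y\in B_0$, let $z(\sigma,y)\in\R^d$ be the solution of
\[
\Phi^{q,r}((\sigma,z),y')=y''.
\]
By \eqref{inv}, the left side, as a function of $z$, has a $2$-Lipschitz inverse. Since $|\Phi^{q,r}((\sigma,0),y')|\le4Lc_0$, we have $|z|\le10Lc_0=1/2$. So \eqref{R} applies at the point $(\sigma,z)$. The bound $|U^{q,r}|\le2L$ shows that $z$ is uniformly Lipschitz in $y$. Therefore the matrix
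\[
V(\sigma,y)=U^{q,r}((\sigma,z(\sigma,y)),y')
\]
satisfies
\begin{equation}\label{V1}
|V|\le2L,\qquad|V(\sigma,y)-V(\sigma,\tilde y)|\le C|y-\tilde y|.
\end{equation}
In terms of the original coordinates,
\[
V(\sigma,y)=r\delta_r^{-1}\big[W(\Lambda y,r(y'-\sigma))-U(q,q'+ry')\big],
\]
and the second term does not depend on $\sigma$. It follows that, for $y\in B_0$ and $\zeta=(\xi,\eta)\ne0$,
\begin{equation}\label{V2}
|\{|\sigma|\le c_0:\ |\xi+V(\sigma,y)^T\eta|\le\theta|\zeta|\}|\le C(\theta+r)^\beta.
\end{equation}
Indeed, this is \eqref{N} if $|\eta|\ge|\zeta|/(8L)$, and otherwise $|\xi+V^T\eta|\ge|\zeta|/2$ for every $\sigma$.

Define $w_\sigma$ by requiring, for test functions $f$, that
\[
\int w_\sigma f\,dy=\iint f(u,\Phi^{q,r}(x,u))\,b(x,u)\,g(x)\,du\,dx'',\qquad x=(\sigma,x'').
\]
Define $h_{\sigma,i}$ in the same way, with $\partial_{u_i}b$ in place of $b$. By \eqref{inv}, these are functions, supported in $B_0$, and
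\begin{equation}\label{wh}
R^*g=\int w_\sigma\,d\sigma,\qquad\int\Big(\|w_\sigma\|_2^2+\sum_i\|h_{\sigma,i}\|_2^2\Big)d\sigma\le C\|g\|_2^2.
\end{equation}
Let $V_i$ be the columns of $V$. The $u_i$-derivative of $f(u,\Phi^{q,r}(x,u))$ is the value of $\partial_{y_i}f+V_i(\sigma,y)\cdot\nabla_{y''}f$ at $y=(u,\Phi^{q,r}(x,u))$. An integration by parts in $u_i$ thus gives, in the sense of distributions,
\begin{equation}\label{transport}
\partial_{y_i}w_\sigma+\operatorname{div}_{y''}\big(V_i(\sigma,y)w_\sigma\big)=h_{\sigma,i},\qquad1\le i\le k.
\end{equation}
No derivative has fallen on a Jacobian.

We are now in the setting of velocity averaging. We use the argument of Golse, Lions, Perthame and Sentis \cite{GLPS}, after freezing the coefficients. For averaging lemmas with variable coefficients, see \cite{GG} and \cite{LM}.

Fix $\mu\ge1$ and put $\Delta_\mu=P_{2\mu}-P_\mu$. Choose smooth real functions $\omega_\nu$ with $\sum\omega_\nu^2=1$ and $|\nabla\omega_\nu|\le C\mu^{1/2}$, whose supports have bounded overlap and diameter at most $C\mu^{-1/2}$. Then
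\[
\Big(\sum_\nu|\omega_\nu(y)-\omega_\nu(\tilde y)|^2\Big)^{1/2}\le C\mu^{1/2}|y-\tilde y|.
\]
By Young's inequality, the $\ell^2$-valued commutator $([\omega_\nu,\Delta_\mu])_\nu$ has norm $O(\mu^{-1/2})$ on $L^2$. Hence, for every $w\in L^2$,
\begin{equation}\label{comm}
\Big|\,\|\Delta_\mu w\|_2-\Big(\sum_\nu\|\Delta_\mu(\omega_\nu w)\|_2^2\Big)^{1/2}\Big|\le C\mu^{-1/2}\|w\|_2.
\end{equation}

We need only those $\nu$ for which there is a point $y_\nu\in B_0\cap\supp\omega_\nu$. Write $v=v_{\nu,\sigma}=\omega_\nu w_\sigma$. By \eqref{transport},
\[
\partial_{y_i}v+V_i(\sigma,y_\nu)\cdot\nabla_{y''}v=A_i+\operatorname{div}_{y''}B_i,
\]
where
\begin{align*}
A_i&=\omega_\nu h_{\sigma,i}+(\partial_{y_i}\omega_\nu+V_i\cdot\nabla_{y''}\omega_\nu)w_\sigma,\\
B_i&=(V_i(\sigma,y_\nu)-V_i(\sigma,y))\,v.
\end{align*}
From \eqref{V1} and \eqref{wh},
\begin{equation}\label{err}
\sum_{\nu,i}\int\big(\mu^{-2}\|A_i\|_2^2+\|B_i\|_2^2\big)\,d\sigma\le C\mu^{-1}\|g\|_2^2.
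\end{equation}

Take Fourier transforms in $y$, and fix $\zeta$ with $|\zeta|\approx\mu$. We split the $\sigma$-integral into the set in \eqref{V2}, with $y=y_\nu$, and its complement. On the complement we use the equations for $v$ and divide by the symbol. The Cauchy--Schwarz inequality gives
\[
\Big|\int\hat v\,d\sigma\Big|^2\le C(\theta+r)^\beta\int|\hat v|^2\,d\sigma+C\theta^{-2}\sum_i\int\big(\mu^{-2}|\hat A_i|^2+|\hat B_i|^2\big)\,d\sigma.
\]
We take $\theta=\mu^{-1/4}$, multiply by the square of the symbol of $\Delta_\mu$, integrate in $\zeta$, and sum in $\nu$. We then use \eqref{err}, and apply \eqref{comm} both to $R^*g$ and to each $w_\sigma$. The result is
\[
\|\Delta_\mu R^*g\|_2^2\le Cr^\beta\int\|\Delta_\mu w_\sigma\|_2^2\,d\sigma+C\mu^{-\beta/4}\|g\|_2^2.
\]
Finally we sum over $\mu=\lambda,2\lambda,4\lambda,\dots$. The symbols of the $\Delta_\mu$ have boundedly overlapping supports, so \eqref{wh} yields \eqref{claim}. This proves the claim, and with it Theorem~\ref{t1}.

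\section{Proof of Theorem~\ref{t2}, and two examples}

As before we work near a point of $F$, which we take to be the origin. We may assume that the $c_l$ are bounded and Lipschitz on $\R^n$, and that $|c_l|\ge c>0$ on $O_1$. Multiply each $c_l(x)t^l$ by a smooth cutoff in $t$, equal to $1$ for $|t|\le2$. The family then has the form \eqref{graph}, with $k=1$, $\tau(x,s)=s$ and $U$ bounded. Take $\delta_r=\operatorname{diag}(r^2,\dots,r^n)$. For $|x|,|u|\le1$, the components of $U^{q,r}(x,u)$ are
\[
l\big[c_l(\Lambda x)(u-x_1)^{l-1}-c_l(q)u^{l-1}\big],\qquad2\le l\le n.
\]
Thus \eqref{R} follows from \eqref{Lam}.

Since $|X(y,s)-y|\le C|s|$, we have for $|s|\le1$ and $|\eta|=1$ that
\[
\xi+rW(y,rs)^T\delta_r^{-1}\eta=\xi+\sum_{l=2}^nl\,\eta_l\,c_l(y)s^{l-1}+O(r).
\]
The polynomial on the right has degree at most $n-1$, and one of its coefficients is bounded away from zero.  The standard sublevel set estimate for polynomials gives \eqref{N}, with $\beta=1/(n-1)$. This is where the term $r$ in \eqref{N} is needed. Sections 3 and 4 now prove Theorem~\ref{t2}.

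We finish with the examples promised in Remark (3). They are adaptations of two classical constructions, the flat curves discussed in \cite{SW} and the Besicovitch set.

\begin{exa}
There is a $C^{1,1}$ function $g$, with $|g''|=1$ almost everywhere near $0$, for which the maximal function along $\gamma(x,t)=x+(t,g(t))$ is unbounded from $L^p(\R^2)$ to $L^p([-1,1]^2)$, for every $p<\infty$ and every $r_*$. Here $Y=(1,g')$ and $Z=(0,g'')$. So \eqref{curv} holds with the nonconvex set $\mathcal K=\{(0,\pm1)\}$.

For $N=2,4,8,\dots$ and $N\le j<2N$, put $\varepsilon_N=2^{-10N}$ and $h_j=(j-N)\varepsilon_N$. Then $|h_j-h_{j+1}|\le2^{-2j-4}$. On $I_j=[2^{-j},2^{1-j}]$, we start $g$ at height $h_{j+1}$ with slope zero. On two consecutive intervals of length $|h_j-h_{j+1}|^{1/2}$, we let $g''$ be $\pm1$ and then $\mp1$, so as to reach height $h_j$ with slope zero. This uses at most half of $I_j$. We cut the rest into short equal pieces, and let $g''$ be $1,-1,-1,1$ on the four quarters of each. If the pieces are short enough, then $|g-h_j|\le\varepsilon_N/4$ on the right half of $I_j$. Finally we set $g(0)=0$ and make $g$ even.

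Let $f$ be the characteristic function of $[-2,2]\times[-\varepsilon_N/2,\varepsilon_N/2]$. For large $N$, we have $Mf\ge1/4$ on each of the $N$ disjoint rectangles
\[
|x_1|\le1,\qquad|x_2+h_j|\le\varepsilon_N/4,\qquad N\le j<2N.
\]
Hence the norm of $M$ is at least $cN^{1/p}$.
\end{exa}

\begin{exa}
Let $\gamma(x,t)=x+(t,v(x)t+t^2)$. If $|v|,|\nabla v|\le1/2$, then
\[
Z=\big(0,\ 2-\partial_1v-(v+2t)\partial_2v\big)
\]
lies in $\{0\}\times[1,3]$ for $|t|\le1/4$, and Theorem~\ref{t1} applies. On the other hand, for each $0<\alpha<1$ there is a $v$, of arbitrarily small $C^\alpha$ norm, such that $M$ is unbounded from $L^p(\R^2)$ to $L^p([-1,1]^2)$ for every $p<\infty$ and every $r_*$.

The Besicovitch construction \cite[Chapter X, \S1]{St} provides, for each $N$, a bounded set $E$, a compact set $G$ with $|G|\ge N|E|>0$, and a function $w\in C_0^\infty(\R^2)$, such that
\[
|\{|t|<1:\ x+t(1,w(x))\in E\}|\ge c\qquad\text{for }x\in G,
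\]
with $c>0$ absolute. For small $r,\theta>0$, set
\[
\Psi(x)=\Big(\frac{x_1}{r},\frac{x_2-x_1^2}{\theta r}\Big),\qquad v_N(x)=\omega(x/r)\big(2x_1+\theta w(\Psi(x))\big),
\]
where $\omega\in C_0^\infty$ equals $1$ on a large disc depending only on $G$. If $x\in\Psi^{-1}(G)$ and $v(x)=v_N(x)$, then
\[
\Psi(\gamma(x,rt))=\Psi(x)+t\big(1,w(\Psi(x))\big).
\]
As $\Psi$ has constant Jacobian, testing on the characteristic function of $\Psi^{-1}(E)$ shows that $M$ has norm at least $cN^{1/p}$, provided that $r\le r_*$. Moreover,
\[
\|v_N\|_{C^\alpha}\le C_N(r^{1-\alpha}+\theta^{1-\alpha}r^{-\alpha}).
\]
We choose first $r$ and then $\theta$, so that these norms and the diameters of the supports have arbitrarily small sums over $N$. A sum of translates of the $v_N$, with disjoint supports in $[-1,1]^2$, is the required $v$.
\end{exa}

\end{document}
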